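\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Co}{\mathbb C}
\newcommand{\Di}{\mathbb D}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{C}[Th]{Corollary}
\newtheorem{D}[Th]{Definition}
\newtheorem{Proposition}[Th]{Proposition}

\begin{document}

\title[Failure of the Approximation Property for $H^\infty$]{Banach-valued Holomorphic Functions and the Failure of the Approximation Property for $H^\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Bounded holomorphic function, approximation property, slice algebra, Hardy martingale}
\subjclass[2020]{Primary 46B28. Secondary 30H05, 46J15}

\begin{abstract}
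We prove that the algebra $H^\infty$ of bounded holomorphic functions on the unit disk does not have the approximation property. For every $s<1$ there is a sequence $f_j\in H^\infty$ with $\|f_j\|\le\log^{-s}(j+1)$ on which the identity cannot be approximated by weakly compact operators. Thus the exponent in the theorem of Bourgain and Reinov is sharp. We also show that the slice algebra of $H^\infty$ in two or more variables is strictly larger than the corresponding injective tensor product, although both have the same maximal ideal space. Finally, $H^\infty$ has $d$-dimensional subspaces on which no finite rank operator of norm less than $cd^{1/3}$ is the identity.
\end{abstract}

\maketitle

\section{Formulation of Main Results}

\subsection{}
Let $H^\infty$ be the algebra of bounded holomorphic functions on the unit disk $\Di$ with the supremum norm. This paper concerns the following question. Is every holomorphic function on $\Di$ with relatively compact image in a Banach space a uniform limit of bounded holomorphic functions with finite-dimensional images? We show that it is not, even if the Banach space is $H^\infty$ itself.

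All spaces are complex and all operators are linear and bounded. For a Banach space $B$, let $H_{\rm comp}^\infty(B)$ be the space of holomorphic maps $\Di\to B$ with relatively compact images, equipped with the supremum norm. Let $H^\infty\otimes B$ be the closure in it of the finite sums $\sum f_ib_i$ with $f_i\in H^\infty$, $b_i\in B$. We write $M(A)$ for the maximal ideal space of a commutative unital Banach algebra $A$.

In \cite{Br1} Brudnyi showed that the sheaves of germs of Banach-valued holomorphic functions on $M(H^\infty)$ have vanishing cohomology, and obtained the following corona theorem.

\begin{Th}[Brudnyi]\label{brud}
For every commutative unital Banach algebra $A$, the space $M(H_{\rm comp}^\infty(A))$ is homeomorphic to $M(H^\infty)\times M(A)$.
\end{Th}

For the subalgebra $H^\infty\otimes A$ this formula is elementary. The natural strengthening of Theorem \ref{brud} is therefore the assertion that
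\begin{equation}\label{conj}
H_{\rm comp}^\infty(B)=H^\infty\otimes B\quad\text{for every Banach space } B.
\end{equation}
The methods of \cite{Br1} were later extended to functions with noncompact images and to the polydisk \cite{Br2,Br3,BW}, but \eqref{conj} remained undecided.

\subsection{}
A Banach space has the {\em approximation property} if its identity operator is a limit of finite rank operators, uniformly on compact sets. By a theorem of Grothendieck \cite[Sect.~5.1]{G}, assertion \eqref{conj} holds if and only if $H^\infty$ has this property. Whether it does has been asked since the 1970s; see \cite{L}, and \cite{BW} for a recent statement of the problem. The first space without the approximation property is due to Enflo \cite{E}, and Szankowski \cite{Sz} showed that the algebra of operators on $\ell^2$ is another. In contrast, Jones \cite{J2} proved that $H^1$ has the uniform approximation property and that BMO has the bounded one.

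The closest earlier result for $H^\infty$ is the theorem of Bourgain and Reinov \cite[Th.~9]{BR}, known as the approximation property up to logarithm. It says that the identity can be approximated by finite rank operators uniformly on each sequence $f_j\in H^\infty$ with $\|f_j\|\le 1/\log(j+1)$. Our main result shows that no smaller power of the logarithm will do.

\begin{Th}\label{main}
For every $s\in(0,1)$ there are $c>0$ and functions $f_j\in H^\infty$, $j\in\N$, with $\|f_j\|\le\log^{-s}(j+1)$ such that
\[
\sup_j\|Tf_j-f_j\|\ge c
\]
for every weakly compact operator $T:H^\infty\to H^\infty$. In particular, $H^\infty$ has neither the approximation property nor the compact approximation property.
\end{Th}

Let $M_s\subset M(H^\infty)$ be the set of trivial Gleason parts. Following \cite{Br1}, call a continuous $B$-valued function on an open set $U\subset M(H^\infty)$ holomorphic if it is holomorphic on $U\cap\Di$, and let $H^\infty(U)$ be the algebra of bounded scalar holomorphic functions on $U$. It is proved in \cite{Br1} that $H^\infty$ has the approximation property if and only if, for every $B$ and every holomorphic $f:M(H^\infty)\to B$, each point of $M_s$ has a neighbourhood $U$ with $f|_U\in H^\infty(U)\otimes B$. Hence the obstruction is already local.

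\begin{C}\label{local}
There are a Banach space $B$, a holomorphic function $f:M(H^\infty)\to B$ and a point of $M_s$ such that $f|_U\notin H^\infty(U)\otimes B$ for every open neighbourhood $U$ of this point.
\end{C}

\subsection{}
The {\em slice algebra} $S_N(H^\infty)$ consists of the continuous functions on $M(H^\infty)^N$ that belong to $H^\infty$ in each variable separately. It contains the closed subalgebra $H^\infty\otimes\dots\otimes H^\infty$ generated by the functions of one variable. By \cite{Br1}, both algebras have maximal ideal space $M(H^\infty)^N$. The question whether they coincide is recorded as open in \cite{BW}. It is not settled by Theorem \ref{main}, which gives no information on the space $B$ for which \eqref{conj} fails.

\begin{Th}\label{slice}
For every $N\ge 2$,
\[
S_N(H^\infty)\ne H^\infty\otimes\dots\otimes H^\infty\qquad (N\ \text{factors}).
\]
In particular, $H_{\rm comp}^\infty(A)\ne H^\infty\otimes A$ for $A=H^\infty$.
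\end{Th}

\subsection{}
Our last theorem measures the failure of approximation on finite-dimensional subspaces.

\begin{Th}\label{power}
There is $c>0$ with the following property. For every $d\in\N$ there is a $d$-dimensional subspace $E\subset H^\infty$ such that $\|T\|\ge cd^{1/3}$ for every weakly compact operator $T:H^\infty\to H^\infty$ that is the identity on $E$.
\end{Th}

By the Kadec--Snobar theorem there is always a projection onto $E$ of norm at most $d^{1/2}$. We do not know the optimal exponent between $1/3$ and $1/2$.

\subsection{}
All three theorems come from one family of kernels, constructed in Theorem \ref{kernel}. The obstruction is a sequence of trace functionals, as in Enflo's work \cite{E}. The kernels are built from Hardy martingales \cite{Ga} and moved to the circle by a standard lacunary substitution, cf.\ \cite{M}. Their combinatorial ingredient is the randomized test that compares two messages by evaluating the associated polynomials at one point of a finite field; see \cite{KN}. We iterate this test along a tree. That step was suggested by the filtrations without good self-couplings found by Vershik \cite{V} and Tsirelson \cite{T}. Damping earlier terms by later analytic factors goes back to Jones \cite{J1}, and the random signs in Section 5 are chosen in the manner of Schulman's tree codes \cite{Sc}.

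Apart from textbook facts, the proofs of Theorems \ref{main}, \ref{slice} and \ref{power} use only Theorem \ref{woj} below. In Section 6 we draw consequences for other domains and for the disk algebra.

\section{Hardy Martingales and Trace Functionals}

\subsection{}
Let $\X$ be the space of bounded sequences $(f_n)_{n\in\N}$ in $H^\infty$ with norm $\sup_n\|f_n\|$. We write $\pi_n:\X\to H^\infty$ and $\iota_n:H^\infty\to\X$ for the coordinate projections and embeddings. The following result is proved in \cite{W1}; see also \cite[Ch.~III.E]{W2}.

\begin{Th}[Wojtaszczyk]\label{woj}
There is an isomorphism of Banach spaces $U:\X\to H^\infty$.
\end{Th}

It therefore suffices to prove Theorems \ref{main} and \ref{power} with $\X$ in place of $H^\infty$.

\begin{Lm}\label{weak}
If $T:\X\to\X$ is weakly compact, then $\|T\iota_n\|\to 0$.
\end{Lm}
\begin{proof}
Take any $f_n\in H^\infty$ with $\|f_n\|\le1$. The operator $c_0\to\X$, $(t_n)\mapsto T((t_nf_n)_n)$, is weakly compact. Its adjoint takes values in $\ell^1$, so it is compact by Schur's theorem. Since the unit vectors of $c_0$ tend weakly to zero, $\|T\iota_nf_n\|\to0$.
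\end{proof}

\subsection{}
Let $\T$ be the unit circle and $\mu$ its normalized Lebesgue measure. An {\em ordered torus} is a group $\Omega=\T^V$, where $V$ is a finite linearly ordered set. Its points are $\omega=(z_v)_{v\in V}$ and its Haar probability measure is $d\omega$. Call $\nu\in\Z^V$ {\em positive} if $\nu\ne0$ and the last nonzero coordinate of $\nu$ is positive. Let $H(\Omega)$ be the space of bounded Borel functions $f$ on $\Omega$ such that $\hat f(\nu)=0$ unless $\nu$ is positive. These are the bounded Hardy martingales of mean zero. Computing Fourier coefficients gives the following rule.

\begin{Lm}\label{rule}
Let $V',V''\subset V$, and suppose that each element of $V'$ precedes each element of $V''$. If $a$ is a bounded Borel function on $\T^{V'}$ and $f\in H(\T^{V''})$, then $af\in H(\T^V)$.
\end{Lm}

Identify $V$ with $\{1,\dots,|V|\}$. For $M\in\N$ let $\Phi_M$ be the product of the Fej\'er kernels of degree $M$ in the coordinates of $\Omega$. For a bounded Borel function $f$ put
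\[
Jf(z):=(\Phi_M*f)\bigl(z^{2M+1},z^{(2M+1)^2},\dots,z^{(2M+1)^{|V|}}\bigr),\qquad z\in\T.
\]
Then $Jf$ is a trigonometric polynomial whose degree is bounded independently of $f$. Moreover, $Jf(z)=\int f\,d\lambda_z$ for a probability measure $\lambda_z$ on $\Omega$.

On the set $\max_i|\nu_i|\le M$ the map $\nu\mapsto\sum_i\nu_i(2M+1)^i$ is injective, and it sends positive vectors to positive integers. Consequently $J$ maps $H(\Omega)$ to holomorphic polynomials vanishing at $0$. Also, for bounded Borel $f$ and $g$,
\begin{equation}\label{fejer}
\int_\T Jf\,Jg\,d\mu=\int_\Omega(\Phi_M*f)(\Phi_M*g)\,d\omega\longrightarrow\int_\Omega fg\,d\omega\quad\text{as } M\to\infty.
\end{equation}

\subsection{}
Let $(\Omega_n)_{n\in\N}$ be a sequence of ordered tori.

\begin{D}\label{system}
A {\em system of kernels} is a family $h$ of functions $h_{m,n}:\Omega_m\times\Omega_n\to\Co$, $m,n\in\N$, such that
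\begin{itemize}
\item[(i)] $\|h\|:=\sup_{m,n}\sup|h_{m,n}|<\infty$;
\item[(ii)] each $h_{m,n}$ is a finite sum of products $f(\omega)g(\omega')$ of bounded Borel functions;
\item[(iii)] $h_{m,n}(\cdot,\omega')\in H(\Omega_m)$ for all $m,n$ and $\omega'\in\Omega_n$.
\end{itemize}
The system is {\em analytic off the diagonal} if, in addition, $h_{m,n}(\omega,\cdot)\in H(\Omega_n)$ for all $m\ne n$ and $\omega\in\Omega_m$.
\end{D}

Fix integers $M_n$, and let $J_n$ and $\lambda_{n,z}$ be the corresponding operators and measures for $\Omega_n$. For a system $h$ put
\[
\tilde h_{m,n}(z,w):=\iint h_{m,n}\,d\lambda_{m,z}\,d\lambda_{n,w},\qquad z,w\in\T.
\]
This function is bounded by $\|h\|$. In $z$ it is a holomorphic polynomial vanishing at $0$. In $w$ it is a trigonometric polynomial whose degree is bounded independently of $m$. Hence
\begin{equation}\label{vector}
\tilde h_n(w):=\bigl(\tilde h_{m,n}(\cdot,w)\bigr)_{m\in\N}=\sum_j\xi_{n,j}w^j,\qquad \xi_{n,j}\in\X,
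\end{equation}
is an $\X$-valued trigonometric polynomial. If $h$ is analytic off the diagonal, then $\tilde h_{m,n}(z,\cdot)$ is a holomorphic polynomial vanishing at $0$ whenever $m\ne n$. That is,
\begin{equation}\label{support}
\pi_m\xi_{n,j}=0\quad\text{for } j\le0 \text{ and } m\ne n.
\end{equation}

For an operator $T:\X\to\X$ define the trace functionals
\[
\beta_n(h,T):=\lim_{r\to1^-}\int_\T\bigl(\pi_nT\tilde h_n(w)\bigr)(rw)\,d\mu(w)=\sum_{j\le0}\widehat{\pi_nT\xi_{n,j}}(-j).
\]
They are linear in $h$ and in $T$.

\begin{Proposition}\label{trace}
Let $h$ be a system of kernels.
\begin{itemize}
\item[(a)] $|\beta_n(h,T)|\le\max_{w\in\T}\|T\tilde h_n(w)\|\le\|T\|\,\|h\|$.
\item[(b)] $\beta_n(h,I)=\int_\T\tilde h_{n,n}(w,w)\,d\mu(w)$. The integers $M_n$ can be chosen, depending on $h$, so that
\[
\Bigl|\beta_n(h,I)-\int_{\Omega_n}h_{n,n}(\omega,\omega)\,d\omega\Bigr|\le\frac14\quad\text{for all } n.
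\]
\item[(c)] If $h$ is analytic off the diagonal and $T$ is weakly compact, then $\beta_n(h,T)\to0$, for any choice of the $M_n$.
\end{itemize}
\end{Proposition}
\begin{proof}
Part (a) and the formula in (b) follow from the definition. The rest of (b) follows from \eqref{fejer} and condition (ii). In the setting of (c), only the vectors $\xi_{n,j}$ with $j\le0$ enter $\beta_n(h,T)$, and $\xi_{n,j}=\iota_n\pi_n\xi_{n,j}$ for these by \eqref{support}. Therefore
\[
|\beta_n(h,T)|=|\beta_n(h,T\iota_n\pi_n)|\le\|T\iota_n\|\,\|h\|,
\]
and Lemma \ref{weak} applies.
\end{proof}

\section{Kernels Analytic off the Diagonal}

\subsection{}
A kernel on $\Omega\times\Omega$ that satisfies (ii) and lies in $H(\Omega)$ in each variable has integral zero over the diagonal. So it cannot be close to $1$ there. We construct kernels $k_{n,n}$ that are close to $1$ on the diagonal, but form a compact family together with separately analytic kernels $k_{m,n}$, $m\ne n$. We write $k(\omega,\omega')$ for $k_{m,n}(\omega,\omega')$ when $\omega\in\Omega_m$ and $\omega'\in\Omega_n$.

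\begin{Th}\label{kernel}
Let $s\in(0,1)$. There are an integer $R\ge2$, numbers $\theta\in(0,R^{-s})$ and $C>0$, ordered tori $\Omega_n$, a Borel map $x$ from $\bigsqcup_n\Omega_n$ to a finite set, and a system of kernels $k$, analytic off the diagonal, with the following properties.
\begin{itemize}
\item[(a)] $|1-k(\omega,\omega')|\le20$ for all $\omega,\omega'$, and $|1-k(\omega,\omega')|\le\frac14$ if $x(\omega)=x(\omega')$.
\item[(b)] For every $\ell\in\N$ there is a partition of $\bigsqcup_n\Omega_n$ into at most $\exp(C\ell R^\ell)$ Borel sets such that
\[
\sup_\omega|k(\omega,\omega')-k(\omega,\omega'')|\le C\theta^\ell
\]
whenever $\omega'$ and $\omega''$ lie in the same set. The supremum is over $\bigsqcup_m\Omega_m$.
\end{itemize}
\end{Th}

The proof occupies the rest of the section. Put $\alpha:=R^{-(1+s)/2}$ and $\theta:=40\alpha$, where $R$ is so large that
\begin{equation}\label{param}
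\theta\le\frac12,\qquad \theta<R^{-s},\qquad \Bigl(1-\frac\alpha2\Bigr)^R\le\alpha.
\end{equation}
Fix a prime $q\ge8\pi R/\alpha$ and identify the field $\F_q$ with $\{0,\dots,q-1\}$. For $z=e^{it}$, $0\le t<2\pi$, let $\sigma(z):=\lfloor qt/2\pi\rfloor\in\F_q$.

\begin{Lm}\label{peak}
For every nonzero polynomial $Q\in\F_q[X]$ of degree at most $2R$ there is a rational function $p_Q$, without poles in $\bar\Di$, such that $p_Q(0)=0$ and, for $z\in\T$,
\[
|1-p_Q(z)|\le2,\qquad\text{and}\qquad |1-p_Q(z)|\le\alpha\ \text{ if }\ Q(\sigma(z))=0.
\]
\end{Lm}
\begin{proof}
Let $\zeta_a:=e^{2\pi ia/q}$ and $r:=1-\frac1{2R}$. Define
\[
1-p_Q(z):=\prod_{a\in\F_q,\ Q(a)=0}\frac{1-\bar\zeta_az}{1-r\bar\zeta_az}.
\]
There are at most $2R$ factors. On $\T$ each has modulus at most $\frac2{1+r}=(1-\frac1{4R})^{-1}$, and $(1-\frac1{4R})^{-2R}\le2$ by Bernoulli's inequality. If $\sigma(z)=a$ is a root of $Q$, the corresponding factor has modulus at most $\frac{2\pi/q}{1-r}=\frac{4\pi R}q\le\frac\alpha2$.
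\end{proof}

We also put $p_0:=0$. Then $p_Q\in H(\T)$ and $|p_Q|\le3$ on $\T$ for all $Q$. Let $L\ge1$ be a common Lipschitz constant on $\T$ of these finitely many functions.

\subsection{The tori}
Let $V_n$ be the tree of words $v$ of length $|v|\le n$ in the alphabet $\{1,\dots,R\}$. Its root is the empty word $\emptyset$, and the children of a word $v$ with $|v|<n$ are $v1,\dots,vR$. The {\em subtree} of $v$ consists of the words that begin with $v$. Order $V_n$ recursively: within the subtree of $v$, list first the subtree of $v1$, then that of $v2$, and so on, and put $v$ itself last. Set $\Omega_n:=\T^{V_n}$.

To $\omega=(z_v)\in\Omega_n$ we attach polynomials $P_v\in\F_q[X]$ and {\em fingerprints} $x_v\in\F_q^2$, starting from the leaves.
\begin{itemize}
\item If $|v|=n$, then $P_v:=X^{2R}$.
\item If $|v|<n$, then $P_v$ is the polynomial of degree less than $2R$ whose vector of coefficients is $(x_{v1},\dots,x_{vR})\in\F_q^{2R}$.
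\item In both cases $x_v:=\bigl(\sigma(z_v),P_v(\sigma(z_v))\bigr)$.
\end{itemize}
Thus $x_v$ depends only on the coordinates in the subtree of $v$, and $P_v$ depends only on those of them that precede $z_v$. The map in the theorem is $x(\omega):=x_\emptyset$.

\subsection{The kernels}
Let $\omega\in\Omega_m$ and $\omega'\in\Omega_n$. Primes will mark the objects attached to $\omega'$. For $|v|\le\min(m,n)$ put
\[
Q_v:=P_v-P_v',\qquad b_v:=p_{Q_v}(z_v)\,p_{Q_v}(z_v').
\]
We say that $v$ {\em agrees} if $x_v=x'_v$. If $v$ agrees, then $\sigma(z_v)=\sigma(z'_v)$ and this element is a root of $Q_v$. Writing $1-b_v=(1-p_{Q_v}(z_v))+p_{Q_v}(z_v)(1-p_{Q_v}(z_v'))$, we obtain from Lemma \ref{peak}
\begin{equation}\label{bv}
|1-b_v|\le10,\qquad\text{and}\qquad |1-b_v|\le4\alpha\ \text{ if $v$ agrees and } Q_v\ne0.
\end{equation}

Call $v$ {\em terminal} if $|v|=\min(m,n)$. For terminal $v$ set
\begin{equation}\label{terminal}
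k_v:=b_v\quad\text{if } m\ne n,\qquad k_v:=z_v\overline{z'_v}\quad\text{if } m=n.
\end{equation}
If $m\ne n$, exactly one of $P_v$, $P'_v$ has degree $2R$ at a terminal $v$, so $Q_v\ne0$ there.

For $|v|<\min(m,n)$, let $W_{vj}:=1$ if all of $v1,\dots,v(j-1)$ agree, and $W_{vj}:=0$ otherwise. In particular $W_{v1}=1$. Define $k_v$ by
\begin{equation}\label{recur}
1-k_v:=(1-b_v)\prod_{j=1}^R(1-\alpha W_{vj}k_{vj}).
\end{equation}
Finally, $k_{m,n}(\omega,\omega'):=k_\emptyset$. These kernels are polynomials in functions that satisfy condition (ii) of Definition \ref{system}, so they satisfy it too.

\begin{Lm}\label{analytic}
$k_{m,n}(\cdot,\omega')\in H(\Omega_m)$ for all $m,n$, and $k_{m,n}(\omega,\cdot)\in H(\Omega_n)$ for $m\ne n$.
\end{Lm}
\begin{proof}
Fix $\omega'$. We show by downward induction on $|v|$ that $k_v$ depends only on the coordinates of $\omega$ in the subtree of $v$, and belongs to the space $H$ of the corresponding ordered torus. We have
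\[
b_v=\sum_Q\mathbf 1_{\{Q_v=Q\}}\,p_Q(z_v')\,p_Q(z_v),
\]
and $Q_v$ depends only on coordinates of the subtree that precede $z_v$. By Lemma \ref{rule}, the claim holds for $b_v$ multiplied by any bounded Borel function of these coordinates. It also holds for $z_v\overline{z'_v}$. This covers terminal $v$.

For other $v$, put $\Pi_j:=\prod_{i\le j}(1-\alpha W_{vi}k_{vi})$ and $\Pi_0:=1$. Then \eqref{recur} reads
\[
k_v=\sum_{j=1}^R\alpha W_{vj}\Pi_{j-1}k_{vj}+\Pi_Rb_v.
\]
The factor $W_{vj}\Pi_{j-1}$ depends only on the subtrees of $v1,\dots,v(j-1)$, which precede the subtree of $vj$. The factor $\Pi_R$ depends only on the subtrees of the children of $v$. So the claim follows from Lemma \ref{rule} and the induction hypothesis.

If $m\ne n$, the definitions involve no complex conjugation, and the same proof applies in the variable $\omega'$.
\end{proof}

\subsection{Estimates}
Keep $\omega$ and $\omega'$ fixed. Put $e_v:=1-k_v$ and
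\[
\rho_v:=\tfrac12\ \text{ if $v$ agrees},\qquad \rho_v:=\tfrac1\alpha\ \text{ otherwise}.
\]
For nonterminal $v$ we have $e_v=\Psi_v(e_{v1},\dots,e_{vR})$, where
\[
\Psi_v(t):=(1-b_v)\prod_{j=1}^R(1-\alpha W_{vj}+\alpha W_{vj}t_j),\qquad t\in\Co^R.
\]
Equip $\Co^R$ with the norm $\|t\|_v:=\max_j|t_j|/\rho_{vj}$.

\begin{Lm}\label{contract}
If $\|t\|_v\le1$, then the product in $\Psi_v(t)$ has modulus at most $2$, and $|\Psi_v(t)|\le\frac\theta2\rho_v$. If $\|t\|_v,\|t^*\|_v\le\frac12$, then
\begin{equation}\label{lip}
|\Psi_v(t)-\Psi_v(t^*)|\le\theta\rho_v\|t-t^*\|_v.
\end{equation}
\end{Lm}
\begin{proof}
A factor with $W_{vj}=0$ equals $1$. A factor with $W_{vj}=1$ for which $vj$ agrees has modulus at most $1-\frac\alpha2$. There is at most one other factor, that of the first child which does not agree, and its modulus is at most $2$. This proves the first bound. For the second, there are three cases.
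\begin{itemize}
\item If $v$ does not agree, then $|\Psi_v(t)|\le20=\frac\theta2\rho_v$ by \eqref{bv}.
\item If $v$ agrees and $Q_v\ne0$, then $|\Psi_v(t)|\le8\alpha$ by \eqref{bv}.
\item If $v$ agrees and $Q_v=0$, then $b_v=0$ and all children of $v$ agree. Hence $|\Psi_v(t)|\le(1-\frac\alpha2)^R\le\alpha$ by \eqref{param}.
\end{itemize}
In the last two cases $\frac\theta2\rho_v=10\alpha$, so the bound holds there as well. By the Cauchy estimate, the differential of $\Psi_v$ has norm at most $\theta\rho_v$ on the ball $\|t\|_v\le\frac12$. This gives \eqref{lip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
Let $v$ be terminal. Then $|e_v|\le10$. If $v$ agrees, then $|e_v|\le4\alpha$: for $m\ne n$ this is \eqref{bv}, and for $m=n$ we have $|e_v|=|z_v-z'_v|\le2\pi/q\le\alpha$. Thus the inequality
\begin{equation}\label{size}
|e_v|\le\tfrac\theta2\rho_v\le\tfrac14\rho_v
\end{equation}
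holds for terminal $v$. By Lemma \ref{contract} and induction it holds for all $v$. Taking $v=\emptyset$ gives (a). Together with Lemma \ref{analytic}, this shows that $k$ is a system of kernels, analytic off the diagonal.

To prove (b), fix $\ell$ and divide $\T$ into at most $7\theta^{-\ell}$ arcs of length at most $\theta^\ell$. The {\em type} of $\omega'\in\Omega_n$ consists of the number $\min(n,\ell+1)$ and, for every $v$ with $|v|\le\min(n,\ell)$, the fingerprint $x'_v$ and the arc containing $z'_v$. Since $|V_\ell|\le2R^\ell$, the number of types is at most
\[
(\ell+1)\bigl(7q^2\theta^{-\ell}\bigr)^{2R^\ell}\le\exp(C\ell R^\ell).
\]
We partition $\bigsqcup_n\Omega_n$ according to type.

Let $\omega'\in\Omega_{n'}$ and $\omega''\in\Omega_{n''}$ have the same type, and let $\omega\in\Omega_m$. Put
\[
\ell_0:=\min(m,n',\ell)=\min(m,n'',\ell).
\]
For $|v|\le\ell_0$ the pairs $(\omega,\omega')$ and $(\omega,\omega'')$ have the same $\rho_v$ and the same $W_v$. If also $|v|<\ell$, they have the same $Q_v$, so their values of $b_v$ differ by at most $3L\theta^\ell$. Let
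\[
\Delta_v:=|e_v(\omega,\omega')-e_v(\omega,\omega'')|/\rho_v,\qquad |v|\le\ell_0.
\]
For $|v|<\ell_0$ both values of $e_v$ are given by \eqref{recur}. By \eqref{size}, Lemma \ref{contract} and $\rho_v\ge\frac12$,
\begin{equation}\label{delta}
\Delta_v\le\theta\max_j\Delta_{vj}+12L\theta^\ell.
\end{equation}
Now let $|v|=\ell_0$. If $\ell_0=\ell$, then $\Delta_v\le1$ by \eqref{size}. If $\ell_0<\ell$, then $v$ is terminal for both pairs and the same case of \eqref{terminal} applies to both, so $\Delta_v\le6L\theta^\ell$. In either case, iterating \eqref{delta} gives $\Delta_\emptyset\le(1+24L)\theta^\ell$. Since $\rho_\emptyset\le1/\alpha$, this proves (b).
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{slice}}

\subsection{}
Fix $s\in(0,1)$ and let $k$ be the system of Theorem \ref{kernel}. By part (a) of that theorem, $|1-k_{n,n}(\omega,\omega)|\le\frac14$. Choosing the $M_n$ as in Proposition \ref{trace}(b), we get
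\begin{equation}\label{half}
|\beta_n(k,I)|\ge\frac12\quad\text{for all } n.
\end{equation}

\begin{Lm}\label{hull}
There is a sequence $y_j\in\X$ with $\sup_j\|y_j\|\log^s(j+1)<\infty$ such that all the vectors $\tilde k_n(w)$, $n\in\N$, $w\in\T$, lie in the closed absolutely convex hull $\K$ of $\{2y_j\}$. The set $\K$ is compact.
\end{Lm}
\begin{proof}
For $\omega'\in\Omega_n$ put $u(\omega'):=\bigl(J_m(k_{m,n}(\cdot,\omega'))\bigr)_{m}\in\X$. Choose a point in each nonempty set of the $\ell$th partition in Theorem \ref{kernel}(b). Let $u_\ell$ be the function that is constant on each of these sets and equals $u$ at the chosen points, and let $u_0:=0$. The $J_m$ are contractions, so $\|u-u_\ell\|\le C\theta^\ell$ everywhere for $\ell\ge1$. Hence
\[
u=\sum_{\ell\ge1}(u_\ell-u_{\ell-1}).
\]
For a suitable constant $C_1$, the $\ell$th term takes at most $\exp(C_1\ell R^\ell)$ values, each of norm at most $C_1\theta^\ell$.

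List the values of $\ell^2(u_\ell-u_{\ell-1})$ for $\ell=1$, then for $\ell=2$, and so on, as $y_1,y_2,\dots$. If $y_j$ comes from level $\ell$, then $\log(j+1)\le C_2\ell R^\ell$ for a constant $C_2$. Therefore
\[
\|y_j\|\log^s(j+1)\le C_1C_2^s\,\ell^{2+s}(\theta R^s)^\ell,
\]
which is bounded because $\theta R^s<1$. In particular $y_j\to0$, so $\K$ is compact. As $\sum\ell^{-2}<2$, the function $u$ takes values in $\K$. The same is then true of its averages $\tilde k_n(w)=\int_{\Omega_n}u\,d\lambda_{n,w}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T:\X\to\X$ be weakly compact. By Proposition \ref{trace}(a) and Lemma \ref{hull},
\[
|\beta_n(k,I)-\beta_n(k,T)|\le\max_{y\in\K}\|y-Ty\|\le2\sup_j\|y_j-Ty_j\|.
\]
By Proposition \ref{trace}(c), $\beta_n(k,T)\to0$. Now \eqref{half} gives
\[
\sup_j\|Ty_j-y_j\|\ge\frac14.
\]
It remains to take $f_j:=\delta Uy_j$, with $U$ from Theorem \ref{woj} and $\delta>0$ sufficiently small. The set $\{f_j\}\cup\{0\}$ is compact, which gives the last assertion of the theorem.
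\end{proof}

\subsection{}
For the slice algebra we keep only the kernels $k_{m,n}$ with $m$ in a set $\Lambda$ and $n$ outside it. These are analytic in both variables. A counting argument then shows that most choices of $\Lambda$ give a counterexample.

\begin{proof}[Proof of Theorem \ref{slice}]
It suffices to treat $N=2$. Indeed, if a function of the first two variables lies in the $N$-fold tensor product, then fixing the other variables shows that it lies in $H^\infty\otimes H^\infty$. The last assertion also follows from this case, because for $F\in S_2(H^\infty)$ the map $z\mapsto F(z,\cdot)$ belongs to $H_{\rm comp}^\infty(H^\infty)$.

\medskip
\noindent{\em Construction of the functions.}
Let $\Lambda$ be a proper subset of $\N$, and let $P_\Lambda$ be the projection of $\X$ onto the coordinates in $\Lambda$. For $\varphi\in\X^*$ define $L_\Lambda\varphi$ by
\[
(\pi_nL_\Lambda\varphi)(w):=\varphi\bigl(P_\Lambda\tilde k_n(w)\bigr)\quad\text{for } n\notin\Lambda,\qquad \pi_nL_\Lambda\varphi:=0\quad\text{for } n\in\Lambda.
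\]
By \eqref{support} these coordinates are holomorphic polynomials. By Lemma \ref{hull},
\[
\|L_\Lambda\varphi\|\le\max_{y\in\K}|\varphi(P_\Lambda y)|.
\]
Since $P_\Lambda\K$ is compact, $L_\Lambda:\X^*\to\X$ is weak$^*$-to-norm continuous on bounded sets. The same holds for $B_\Lambda:=UL_\Lambda U^*:(H^\infty)^*\to H^\infty$. Regarding $M(H^\infty)$ as a subset of $(H^\infty)^*$, put
\[
F_\Lambda(\chi,\chi'):=\chi'(B_\Lambda\chi),\qquad \chi,\chi'\in M(H^\infty).
\]
This function is continuous and belongs to $H^\infty$ in the second variable. For fixed $\chi'$, the linear functional $\varphi\mapsto\chi'(B_\Lambda\varphi)$ is weak$^*$ continuous on the unit ball of $(H^\infty)^*$. By the Krein--\v Smulian theorem it is the evaluation at some $a_{\chi'}\in H^\infty$. So $F_\Lambda(\cdot,\chi')=a_{\chi'}$, and $F_\Lambda\in S_2(H^\infty)$. We claim that $F_\Lambda\in H^\infty\otimes H^\infty$ for at most countably many $\Lambda$.

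\medskip
\noindent{\em What an approximation would give.}
Put $\varepsilon:=\frac1{10}$, and suppose that $F_\Lambda\in H^\infty\otimes H^\infty$. Choose $a_i,b_i\in H^\infty$, $1\le i\le r$, such that
\[
\sup\Bigl|F_\Lambda-\sum_ia_i\otimes b_i\Bigr|\le\eta:=\varepsilon\|U^{-1}\|^{-2}.
\]
Then $\|a_{\chi'}-\sum_i\chi'(b_i)a_i\|\le\eta$ for all $\chi'$. Hence $\|B_\Lambda\varphi-\sum_i\varphi(a_i)b_i\|\le\eta\|\varphi\|$ for all $\varphi\in(H^\infty)^*$. In terms of $f_i:=U^{-1}a_i$ and $g_i:=U^{-1}b_i$, this yields
\[
\Bigl\|L_\Lambda\varphi-\sum_i\varphi(f_i)g_i\Bigr\|\le\varepsilon\|\varphi\|,\qquad\varphi\in\X^*.
\]
Write $f_{i,m}:=\pi_mf_i$ and $g_{i,n}:=\pi_ng_i$. Let $Z_n\subset\T$ be the set, of full measure, on which all $g_{i,n}$ have radial limits. Taking for $\varphi$ the evaluations of the $m$th coordinate at the points of $\Di$, we obtain
\[
\Bigl\|\pi_m\tilde k_n(w)-\sum_ig_{i,n}(w)f_{i,m}\Bigr\|\le\varepsilon\quad\text{for } m\in\Lambda,\ n\notin\Lambda,\ w\in Z_n.
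\]
Let $\Gamma_\Lambda\subset\K\times\Co^r$ be the closure of the set of points
\[
\bigl(\tilde k_n(w),\,g_{1,n}(w),\dots,g_{r,n}(w)\bigr),\qquad n\notin\Lambda,\ w\in Z_n.
\]
It is nonempty and compact, and
\begin{equation}\label{graph}
\Bigl\|\pi_my-\sum_ic_if_{i,m}\Bigr\|\le\varepsilon\quad\text{for all } m\in\Lambda \text{ and } (y,c_1,\dots,c_r)\in\Gamma_\Lambda.
\end{equation}

\medskip
\noindent{\em Proof of the claim.}
Suppose that $F_\Lambda\in H^\infty\otimes H^\infty$ for uncountably many $\Lambda$. We may add zero terms to the sums. So for some $r$ there are uncountably many $\Lambda$ whose approximations have $r$ terms and satisfy $\|f_i\|,\|g_i\|\le r$. The corresponding sets $\Gamma_\Lambda$ lie in the compact space $\K\times(r\bar\Di)^r$, which we equip with the maximum metric. Its nonempty compact subsets form a compact space in the Hausdorff metric. Hence there are $\Lambda\ne\Lambda'$ such that the distance between $\Gamma_\Lambda$ and $\Gamma_{\Lambda'}$ is less than $\varepsilon/(1+r^2)$.

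Interchanging them if necessary, choose $n\in\Lambda\setminus\Lambda'$. Let $f_i$ be the vectors chosen for $\Lambda$, and $g'_i$ those chosen for $\Lambda'$. For almost every $w\in\T$ the point $(\tilde k_n(w),g'_{1,n}(w),\dots,g'_{r,n}(w))$ lies in $\Gamma_{\Lambda'}$. It is therefore within $\varepsilon/(1+r^2)$ of a point of $\Gamma_\Lambda$. Applying \eqref{graph} with $m=n$, we get
\begin{equation}\label{diag}
\Bigl|\tilde k_{n,n}(z,w)-\sum_if_{i,n}(z)g'_{i,n}(w)\Bigr|\le2\varepsilon\quad\text{for almost all } w\in\T\text{ and all } z\in\Di.
\end{equation}
Let $\gamma:=\sum_if_{i,n}(0)g'_{i,n}(0)$. Put $z=0$ in \eqref{diag} and integrate in $w$. Since $\tilde k_{n,n}(0,w)=0$, this gives $|\gamma|\le2\varepsilon$. Next put $z=\tau w$, integrate, and let $\tau\to1^-$. This gives $|\beta_n(k,I)-\gamma|\le2\varepsilon$. Thus $|\beta_n(k,I)|\le4\varepsilon<\frac12$, contrary to \eqref{half}. The claim follows, and with it the theorem.
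\end{proof}

\section{Proof of Theorem \ref{power}}

Apply Theorem \ref{kernel} with $s=\frac12$, and let $Y$ be the finite range of the map $x$. Fix $K\in\N$. We work with the tori $\Omega_n^K$, ordered so that the coordinates of each factor precede those of the next. For $\omega=(\omega_1,\dots,\omega_K)\in\Omega_n^K$, let $\zeta_j$ be the last coordinate of $\omega_j$ and put
\[
\mathbf x_j:=(x(\omega_1),\dots,x(\omega_{j-1}))\in Y^{j-1}.
\]
For $\omega\in\Omega_m^K$ and $\omega'\in\Omega_n^K$, put $k_j:=k(\omega_j,\omega'_j)$. Let $W_j:=1$ if $\mathbf x_j=\mathbf x'_j$, and $W_j:=0$ otherwise. We first replace the weights $W_j$ by kernels of small rank.

\begin{Lm}\label{signs}
There are an absolute constant $C_0$ and functions $\epsilon_{j,i}:Y^{j-1}\to\{-1,1\}$, for $1\le j\le K$ and $1\le i\le K^2$, such that the numbers
\[
w_j:=K^{-2}\sum_{i=1}^{K^2}\epsilon_{j,i}(\mathbf x_j)\epsilon_{j,i}(\mathbf x'_j)
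\]
satisfy $\sum_{j=1}^K|w_j-W_j|\le C_0$ for all $\omega,\omega'$.
\end{Lm}
\begin{proof}
Choose all values of all $\epsilon_{j,i}$ independently and uniformly at random. If $W_j=1$, then $w_j=1$. Fix $\mathbf x_K,\mathbf x'_K\in Y^{K-1}$ and signs $\eta_1,\dots,\eta_K$. Then $K^2\sum_{j:\,W_j=0}\eta_jw_j$ is a sum of at most $K^3$ independent uniform signs. By Hoeffding's inequality,
\[
\mathbb P\Bigl(\sum_{j:\,W_j=0}\eta_jw_j>C_0\Bigr)\le\exp(-C_0^2K/2).
\]
There are at most $(2|Y|^2)^K$ choices of $\mathbf x_K$, $\mathbf x'_K$ and the $\eta_j$. If $C_0^2>2\log(2|Y|^2)$, then with positive probability none of these events occurs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{power}]
Let $\phi_{j,i}(\omega):=\epsilon_{j,i}(\mathbf x_j)\zeta_j$. By Lemma \ref{rule}, this function belongs to $H(\Omega_m^K)$ for each $m$. Hence
\[
\kappa(\omega,\omega'):=\sum_{j=1}^Kw_j\zeta_j\overline{\zeta'_j}=K^{-2}\sum_{j,i}\phi_{j,i}(\omega)\overline{\phi_{j,i}(\omega')}
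\]
is a system of kernels, and $\kappa(\omega,\omega)=K$. Choose the $M_n$ as in Proposition \ref{trace}(b) for $\kappa$. Then $|\beta_n(\kappa,I)|\ge K-\frac14$ for all $n$. Let $E\subset\X$ be spanned by the $K^3$ vectors $(J_m\phi_{j,i})_{m\in\N}$. All the vectors $\tilde\kappa_n(w)$ lie in $E$.

We now show that $\kappa$ is within a bounded distance of a system that is analytic off the diagonal. Define $G_0:=0$ and
\[
G_j:=G_{j-1}(1-W_jk_j)+W_j\zeta_j\overline{\zeta'_j},\qquad 1\le j\le K.
\]
As long as $x(\omega_j)=x(\omega'_j)$, Theorem \ref{kernel}(a) gives $|G_j|\le\frac14|G_{j-1}|+1$, so $|G_j|\le2$. At the first $j$ with $x(\omega_j)\ne x(\omega'_j)$ we get $|G_j|\le41$. After that the weights vanish and $G_j$ does not change. Thus $|G_K|\le41$. Summing the recursion, we find
\[
G_K=\sum_{j=1}^KW_j\zeta_j\overline{\zeta'_j}-h,\qquad\text{where}\quad h:=\sum_{j=1}^KG_{j-1}W_jk_j.
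\]
The factor $G_{j-1}W_j$ depends only on $\omega_i$ and $\omega'_i$ with $i<j$. By Lemma \ref{rule}, $h$ is a system of kernels, analytic off the diagonal. By Lemma \ref{signs}, $\|\kappa-h\|\le41+C_0$.

Let $T:\X\to\X$ be weakly compact and equal to the identity on $E$. Then $\beta_n(\kappa,T)=\beta_n(\kappa,I)$, and Proposition \ref{trace}(a) gives
\[
K-\tfrac14\le|\beta_n(\kappa,T)|\le|\beta_n(h,T)|+(41+C_0)\|T\|.
\]
By Proposition \ref{trace}(c), $\beta_n(h,T)\to0$. Hence $\|T\|\ge(K-\frac14)/(41+C_0)$. Given $d$, take $K:=\lfloor d^{1/3}\rfloor$, enlarge $E$ to dimension $d$, and apply Theorem \ref{woj}.
\end{proof}

\section{Further Results}

The approximation property passes to complemented subspaces, so Theorem \ref{main} has consequences for other algebras of holomorphic functions.

\begin{C}
Let $S$ be the unit polydisk or the unit ball of $\Co^N$, or a Riemann surface that admits a proper holomorphic map onto $\Di$. Then $H^\infty(S)$ does not have the approximation property.
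\end{C}
\begin{proof}
For the polydisk and the ball, $f\mapsto f(z_1,0,\dots,0)$ is a projection onto a copy of $H^\infty$. For a Riemann surface, such a projection is given by averaging over the fibres of the proper map, with multiplicities.
\end{proof}

By a theorem of Ahlfors, the last case includes the interior of every compact bordered Riemann surface.

A Banach space has the {\em uniform approximation property} if there are a constant $\lambda$ and a function $r$ such that each $d$-dimensional subspace is fixed pointwise by an operator of norm at most $\lambda$ and rank at most $r(d)$. This property implies the approximation property. By a theorem of Heinrich \cite{H}, it holds for a space if and only if it holds for the dual space.

\begin{C}
Neither the disk algebra $A(\Di)$ nor $L^1/H^1_0$ has the uniform approximation property.
\end{C}
\begin{proof}
The dual of $L^1/H^1_0$ is $H^\infty$. By the F.~and M.~Riesz theorem, $L^1/H^1_0$ is complemented in $A(\Di)^*$, so $H^\infty$ is complemented in $A(\Di)^{**}$. Now apply Heinrich's theorem and Theorem \ref{main}.
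\end{proof}

\end{document}
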